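\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gc}{\gamma}
\newcommand{\gd}{\delta}
\newcommand{\sm}{\setminus}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Palette sparsification for the Dinitz problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give each cell of an $n\times n$ array an arbitrary list of $n$ colors, and let each cell independently keep $C\log n$ of its colors at random, where $C$ is a suitable absolute constant. We prove that, with probability tending to 1, the cells can be colored from the remaining lists with no color repeated in a row or column.

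This is best possible up to the value of $C$. For large $n$ it contains both Galvin's solution of the Dinitz problem and the threshold for Latin squares found by Keevash and by Jain and Pham.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Suppose each cell $e$ of an $n\times n$ array has a list $S_e$ of colors. An \emph{$S$-coloring} gives each cell a color from its list so that no color is repeated in a row or column. Equivalently, it is a list edge-coloring of $K_{n,n}$. Dinitz asked whether lists of size $n$ always suffice (see \cite{ERT}). Janssen \cite{Jan} settled the case of proper rectangles, and Galvin \cite{Gal} answered the question.

\begin{thm}[\cite{Gal}]\label{TG}
If all lists have size $n$, then there is an $S$-coloring.
\end{thm}

We are interested in how much of the lists such a theorem needs. The palette sparsification theorem of Assadi, Chen and Khanna \cite{ACK} says that, for $(\Delta+1)$-coloring an $n$-vertex graph, $O(\log n)$ random colors per vertex are enough. Kahn and Kenney \cite{KK1} found the right constant and then extended their result to arbitrary lists of size $\Delta+1$ \cite{KK2}; see also \cite{AA,AK}. In these theorems a coloring from the full lists can be found greedily.

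The closing discussion of \cite{KK1} sets two directions side by side. One is sampling from arbitrary lists, introduced by Alon and Assadi \cite{AA}. The other is the following answer to a question of Johansson, which was preceded by the bounds in \cite{SSS,KKKMO}. Here the palette is about half as large as greedy coloring requires, but all the lists are equal.

\begin{thm}[Keevash \cite{Kee}, Jain and Pham \cite{JP}]\label{TKJP}
For a suitable constant $C$, if the lists $L_e$ are independent uniform $(C\log n)$-subsets of $[n]$, then w.h.p.\footnote{That is, with probability tending to 1 as $n\to\infty$. Logarithms are natural.} there is an $L$-coloring.
\end{thm}

Our result joins the two directions.

\begin{thm}\label{TMain}
There is an absolute constant $C$ with the following property. Let the $S_e$ be arbitrary lists of size $n$, and let the $L_e$ be independent, with $L_e$ a uniform $(C\log n)$-subset of $S_e$. Then w.h.p.\ there is an $L$-coloring.
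\end{thm}

The error probability is uniform in $S$. The order $\log n$ is necessary, since when the lists are equal every color must survive somewhere in every row. We know of no earlier version of Theorem~\ref{TMain}, even with $o(n)$ in place of $C\log n$. The proof also shows that every instance has at least $(cn)^{n^2}$ colorings, for an absolute $c>0$.

We do not use Theorem~\ref{TG} or the kernel method, so for large $n$ we obtain a different solution of the Dinitz problem. Some departure from Galvin's argument is to be expected: his theorem holds for all bipartite graphs, while its sparsified form does not (see Section~\ref{Disc}). The next section outlines the proof and the rest of the paper.

\section{Sketch}\label{Sketch}

Rows and columns are \emph{lines}. We use $i$ for rows, $j$ for columns, $v$ for lines and $\gc$ for colors. A \emph{pair} is a couple $(v,\gc)$. A \emph{triple} is a couple $(ij,\gc)$ with $\gc\in S_{ij}$, which we identify with the hyperedge $\{ij,(i,\gc),(j,\gc)\}$. An $S$-coloring is then a matching of triples covering all the cells.

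Let $w(v,\gc)$ be the fraction of the cells of $v$ whose lists contain $\gc$, and put $u=1-w$. Giving each triple weight $1/n$ puts load 1 on each cell and load $w(v,\gc)$ on the pair $(v,\gc)$. We want to round this fractional coloring in a way that is spread out enough for the theorem of Frankston, Kahn, Narayanan and Park. Approximate rounding is not hard. The difficulty is that pairs of load nearly 1 leave no room for error.

Given $\eps$, call a pair \emph{loose} if $u\ge\eps$ and \emph{tight} otherwise. An \emph{augmenting path} is one of the following:
\begin{itemize}
\item a triple whose two pairs are loose (such a path is counted $n^2$ times);
\item three triples $(i'j,\gc),(ij,\gc),(ij',\gc)$, with $(i',\gc),(j',\gc)$ loose and $(i,\gc),(j,\gc)$ tight.
\end{itemize}

\begin{lemma}\label{LDich}
For small $\eps>0$, at least one of the following holds.

\noindent{\rm (I)} There are at least $\eps^3n^5$ augmenting paths.

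\noindent{\rm (II)} There are sets $A_\gc$ of rows and $B_\gc$ of columns such that
\begin{equation}\label{add}
\mathbf 1[\gc\in S_{ij}]=\mathbf 1[i\in A_\gc]+\mathbf 1[j\in B_\gc]
\end{equation}
for all but $12\eps n^3$ choices of $(i,j,\gc)$.
\end{lemma}

\hd{Slack.}
In case (I) we push weight along augmenting paths. This makes room at every line except those whose lists are nearly constant. We then color almost everything by a nibble, and finish each nearly constant line by Hall's Theorem, using cells where the crossing line has room. This is done in Sections~\ref{Slack} and~\ref{Cover}.

\hd{Additive lists.}
In case (II) there may be no room at all. A typical list then consists of colors common to nearly all cells, colors belonging to its row, and colors belonging to its column. The other triples are rare but cannot be ignored, since a coloring may have to use exactly one of them in each row. We choose them directly from the random sample, by solving a flow problem that tracks only what each line will receive. After dealing with the exceptional lines, we are left with a regular problem in which all counts come out exactly. The argument is in Section~\ref{Additive}, and its supporting lemmas are proved in Sections~\ref{Matchings} and~\ref{Halving}.

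\hd{Usage.}
Our small parameters have the form $n^{-a}$ with $a\in(0,1/100]$ fixed. For two of them, $\eps\ll\gd$ means that the exponent of $\gd$ is sufficiently small in terms of the exponent of $\eps$. We write $\eps^*$ for any quantity that is at most $n^{-a}$, for some $a>0$ depending only on the exponent of $\eps$. Thus $\eps^*$ absorbs powers of $\log n$ and, if $\eps\ll\gd$, powers of $1/\gd$. All exponents are eventually absolute constants, and implied constants may depend on them.

We assume $n$ is large and ignore rounding where it is immaterial. ``W.v.h.p.''\ means with probability $1-O(n^{-b})$, for as large a constant $b$ as we need. For a weighting of the edges of a hypergraph, the \emph{load} of a vertex is the total weight of the edges containing it, and the \emph{codegree} of two vertices is the total weight of the edges containing both.

\begin{proof}[Proof of Lemma~\ref{LDich}]
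Suppose (I) fails. If $\gc$ is loose in fewer than $2\eps n$ rows, let $A_\gc$ be its set of tight rows and $B_\gc=\emptyset$. Failing that, do the analogous thing if $\gc$ is loose in fewer than $2\eps n$ columns. There are at most $2n$ such colors, and each violates \eqref{add} at most $3\eps n^2$ times.

For the other colors, let $A_\gc$ and $B_\gc$ consist of the tight rows and columns. There are at most $4n^2$ tight pairs, so at most $4\eps n^3$ violations have $\gc\notin S_{ij}$. Fewer than $\eps^3n^3$ triples have two loose pairs. A triple of one of these colors with two tight pairs is the middle of at least $\eps^2n^2$ augmenting paths, so there are fewer than $\eps n^3$ of those.
\end{proof}

\section{Preliminaries}\label{Prelim}

We use the inequalities of Chernoff, McDiarmid and Freedman without comment. For a nonnegative function or constant $y$, a random set $M$ is \emph{$y$-spread} if $\pr(M\supseteq T)\le\prod_{t\in T}y(t)$ for every $T$. In that case, if $0\le f\le b$, then w.v.h.p.
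\begin{equation}\label{tail}
\sum_{t\in M}f(t)\le 2\sum_t f(t)y(t)+b\log^2n,
\end{equation}
because $\E\exp[\sum_{M}f/b]\le\prod(1+y(e^{f/b}-1))\le\exp[2\sum fy/b]$.

\begin{thm}[\cite{FKNP}]\label{TFKNP}
There is a constant $K$ such that the following holds. Suppose $M$ is a $q$-spread random subset of a finite set, with $|M|\le\ell$, and sample each element with probability $Kq\log\ell$. Then the sample contains a possible value of $M$ with probability tending to 1 as $\ell\to\infty$.
\end{thm}

Our matchings are built in boundedly many stages. If a w.v.h.p.\ assertion fails we output $\emptyset$, and conditioning on success at the end costs a factor of at most 2. To bound $\p r(M\supseteq T)$ we may assume $T$ is a matching, so that its members involve different vertices, and we may specify which stage supplies each member, at a cost of $O(1)^{|T|}$.

We need the following form of the Local Lemma \cite[Theorem 2.1]{HSS}. For events in a product space, write $A\sim B$ if they share a variable. If the bad events satisfy $\pr(B)\le z_B\prod_{B'\sim B}(1-z_{B'})$, then for every event $A$,
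\begin{equation}\label{LLL}
\pr(A\mid\text{no bad event})\le \pr(A)\prod_{B\sim A}(1-z_B)^{-1}.
\end{equation}

\begin{lemma}\label{LTasks}
Suppose each of several tasks has a probability distribution on sets of size at most 5, and each element is chosen with total probability at most $1/100$. Then the tasks can choose disjoint sets in such a way that any $k$ specified choices occur with probability at most $2^k$ times the product of their probabilities.
\end{lemma}

\begin{proof}
Use \eqref{LLL}, with a bad event $B$ for each two intersecting choices, and $z_B=2\pr(B)$.
\end{proof}

Two facts from matching theory will be used (see \cite{LoP}). The first is the Mendelsohn--Dulmage Theorem: if $X_1,X_2$ are matchings in a bipartite graph, then some matching covers the left vertices of $X_1$ and the right vertices of $X_2$. The second concerns nonnegative integers $t_v$ with equal sums on the two sides. These are the degrees of a subgraph if and only if
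\begin{equation}\label{ore}
e(A,\overline B)\ge t(A)-t(B)
\end{equation}
for all sets $A$ on the left and $B$ on the right.

Call a graph an \emph{$a$-expander} if at least $a|S|$ edges leave each set $S$ containing at most half the vertices.

\begin{lemma}\label{LDeg}
Let $G$ be a bipartite $2a$-expander. If the integers $t_v=d_G(v)/2\pm a$ have equal sums on the two sides, then they are the degrees of a subgraph.
\end{lemma}

\begin{proof}
Let $S=A\cup B$. Then $2e(A,\overline B)=d_G(A)-d_G(B)+e(S,\overline S)$. The errors $t_v-d_G(v)/2$, signed according to side, sum to zero, so their sum over $S$ is at most $a\min\{|S|,|\overline S|\}$. This gives \eqref{ore}.
\end{proof}

Finally, for $C$ large the lists $L_e$ can be coupled so that w.h.p.\ they contain two independent samples $W_1,W_2$ of the triples, each of density $C_1\log n/n$, with $C_1$ as large as we like. By Theorem~\ref{TFKNP}, applied to $W_2$, it is enough to show that
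\begin{equation}\label{goal}
\begin{minipage}{0.8\textwidth}\itshape
w.h.p.\ $W_1$ is such that there is a random $S$-coloring consisting of triples of $W_1$ together with an $O(1/n)$-spread set of triples.
\end{minipage}
\end{equation}
We apply Lemma~\ref{LDich} with $\eps=\eps_0$, where $n^{-1/100}\ll\eps_0$.

\section{Slack}\label{Slack}

Here we prove \eqref{goal} in case (I), without using $W_1$. The main tool is the next lemma, whose proof is postponed to Section~\ref{Cover}.

\begin{lemma}\label{LCover}
Let $\eps\ll\sigma\ll\gd$. Consider a hypergraph of size $n^{O(1)}$ whose edges have sizes between 2 and 5, with weightings $0\le x\le y$, where $y$ has loads at most 10 and codegrees at most $\eps$. Suppose each vertex is of one of four kinds.
\begin{itemize}
\item A \emph{token} has $x$-load $1\pm\eps$. The edges containing it and no other token have $y$-weight at least $\sigma$.
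\item An \emph{ordinary} vertex has $x$-load $1\pm\eps$, of which at least $1/2$ comes from edges without tokens. No edge has two ordinary vertices.
\item A \emph{soft} vertex has $x$-load at most $1-\sigma$.
\item A \emph{gadget} vertex has $x$-load between $1-\sigma^{1/4}$ and $1+\eps$.
\end{itemize}
Suppose the gadget vertices are partitioned into \emph{gadgets}, each carrying a bipartite graph $\Gamma$ with sides of size at most $2n$, such that:

\noindent{\rm (a)} each edge of $\Gamma$, together with some soft vertex of $x$-load at most $1-\gd$, is a hyperedge with $x\ge\gd/n$, and these soft vertices are distinct within a gadget;

\noindent{\rm (b)} the degrees of $\Gamma$ are at least $\gd n$, and on each side they agree to within a factor $1.1$;

\noindent{\rm (c)} $e_\Gamma(A,B)\ge\gd\, e_{\Gamma'}(A,B)-\eps n^2$ for all $A,B$, where $\Gamma'$ is some bipartite graph joining each vertex to at least $90\%$ of the opposite side.

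\noindent
Then there is an $O(y)$-spread matching that covers all tokens, all ordinary vertices, and at least one side of each gadget.
\end{lemma}

Put $\gd=\eps_0^5$ and $\zeta=n^{-1/100}$, and take $\zeta\ll\theta\ll\gd$. For a line $v$ let
\[
U_v=\frac1n\sum_\gc w(v,\gc)u(v,\gc).
\]
This is the average of $|S_e\sm S_{e'}|/n$ over $e,e'\in v$. The triangle inequality therefore gives
\begin{equation}\label{tri}
\frac1n\sum_{\gc\in S_e}u(v,\gc)\ge U_v/2\qquad\text{for every }e\in v.
\end{equation}
Call $v$ \emph{flat} if $U_v\le\theta^2$, and for flat $v$ put $P_v=\{\gc:u(v,\gc)\le\theta\}$. At most $\theta n^2$ triples of a flat line have colors outside $P_v$. Hence $|P_v|=(1\pm2\theta)n$ and $k_v:=\max\{n-|P_v|,0\}\le\theta n$.

\hd{Making room.}
Discard each augmenting path that includes a triple lying in a flat line $v$ and having its color outside $P_v$. At least half the paths remain, and none of them has a loose pair in a flat line. Define a function $D$ on triples by adding, for each remaining path, $\eps_0/(100n^3)$ to its outer triples (or its only triple) and subtracting the same amount from its middle triple.

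Let $D(e)$ and $D(v,\gc)$ be the sums of $D$ at a cell and at a pair, and put $g_v=\frac1n\sum_{e\in v}D(e)$. Then $0\le D(v,\gc)\le u(v,\gc)/50$ and $0\le g_v\le\eps_0$. The $g_v$ sum to at least $\eps_0^4n/200$ over the rows, and likewise over the columns. So there are sets $I_0$ of rows and $J_0$ of columns, each of size $\gd n$, on which $g_v\ge\gd$. None of these lines is flat.

For each non-flat row $i$ and each $j\in J_0$, now increase $D$ at each triple $(ij,\gc)$ by $\gd u(i,\gc)/(100n)$. Do the same with rows and columns interchanged. By \eqref{tri}, the new values satisfy $g_v\ge\gd^2\theta^2/200$ at all non-flat lines. They also satisfy $g_v=0$ at flat lines, $D(v,\gc)\le u(v,\gc)/4+g_v/2$, and $|D(e)|\le0.1$.

For a triple $t$ in the cell $e$ put
\[
x_0(t)=D(t)+(1-D(e))/n\in[1/(2n),2/n].
\]
Every cell has load 1, and the load of $(v,\gc)$ is
\begin{equation}\label{room}
1-u(v,\gc)+D(v,\gc)-g_v\pm0.1u(v,\gc)\ \le\ 1-u(v,\gc)/2-g_v/2.
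\end{equation}
For flat $v$ and $\gc\in P_v$ this load is at least $1-2\theta$.

\hd{Tokens.}
A flat line $v$ must use at least $k_v$ colors outside $P_v$. To enforce this, mark $k_v$ such triples in each cell of $v$. Since $D$ vanishes on them and $g_v=0$, their total $x_0$-weight is exactly $k_v$.

Call $(v,\gc)$ \emph{heavy} if $k_v\le\sqrt n$ and the triples marked by $v$ with color $\gc$ have weight at least $\zeta$. Let $\lambda$ be the weight of the other triples marked by $v$. Assign to each heavy pair a probability $\pi$, equal to $1+2\sqrt\zeta$ times its load; by \eqref{room}, $\pi\le1-\theta/4$. If $\lambda\ge\sqrt\zeta$, also create $\lceil\lambda\rceil$ \emph{slots}, each with probability $\lambda/\lceil\lambda\rceil$.

These probabilities sum to at least $k_v$. By \cite{Sri} there is a random set of at least $k_v$ heavy pairs and slots that has these marginals and is spread with respect to them. Choose such sets independently for all flat lines. Their members are the tokens.

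At each of its two lines $v$, a triple has one or more versions. Each version has a factor for $x$ and a factor for $y$.
\begin{itemize}
\item If the triple's pair at $v$ is heavy, there is one version. Its factors are $(1/\pi,1/\pi)$ if the pair is a token and $(0,1)$ if not.
\item Otherwise, if $v$ marks the triple and has slots, there is a version with factors $(1/\lambda,1/\lambda)$ for each chosen slot, in which that slot is added to the edge. There is also a version without a slot, with factors $(0,1)$.
\item In all other cases there is one version, with factors $(1,1)$.
\end{itemize}
An edge consists of a triple $t$ and a version at each of its lines. Its weights are $x_0(t)$ times the corresponding factors.

At each line the $x$-factors of a triple have expected sum 1, and at most $4\sqrt n/\zeta$ triples in any cell have random factors. The load of a pair or slot is a sum of independent contributions from the crossing lines. So w.v.h.p.\ codegrees are $\zeta^*$, cells and tokens have $x$-load $1\pm\zeta^*$, and the $x$-loads of non-heavy pairs are within $\zeta^*$ of their $x_0$-loads. Moreover each token has $y$-weight at least $\theta/5$ on edges with no other token.

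For a flat row $i$, form a gadget whose sides are the pairs $(i,\gc)$ with $\gc\in P_i$, and those cells $ij$ with $j\in J_0$ that contain all but $\sqrt\theta n$ colors of $P_i$. Its graph $\Gamma=\Gamma'$, given by the triples, is nearly complete. Do the same for flat columns. The other cells are ordinary, and the remaining pairs are soft.

By \eqref{room}, Lemma~\ref{LCover} applies with parameters $(\zeta^*,\theta^3,\gd/3)$. The resulting matching covers all cells: if it covers the pair side of the gadget of $v$, then it colors at least $|P_v|+k_v\ge n$ cells of $v$, and so covers the cell side too. Edges of a matching use different tokens. Averaging over the choice of tokens therefore shows that the coloring is $O(1/n)$-spread. This proves \eqref{goal} in case (I).

\section{Proof of Lemma~\ref{LCover}}\label{Cover}

We use a nibble with reserves. A spread version of this method appears in \cite{DKP}, with a loss of a small power of the degree. We need the loss to be constant.

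\begin{lemma}\label{LNib}
Consider a hypergraph as in Lemma~\ref{LCover}, with a weighting $x$ whose loads are at most 1 and whose codegrees are at most $\xi$. There is a random matching $M$ such that, if $J$ is the set of uncovered vertices of load at least $1-\xi$, then for all $T$ and $U$,
\[
\pr(M\supseteq T,\ J\supseteq U)\le(\xi^*)^{|U|}\prod_{e\in T}O(x(e)).
\]
\end{lemma}

\begin{proof}
Put $\theta=\xi^{1/100}$ and $q_t=(1-\theta)^t$, and run rounds $t=0,1,\ldots$ while $q_t>\theta$. Initially every vertex is alive. A set is alive if all its vertices are. Let $x_t(e)=x(e)q_t^{1-|e|}$, and let $\ell_t(v)$ be the sum of $x_t(e)$ over the edges $e\ni v$ with $e\sm v$ alive. We will maintain $\ell_t(v)=\ell_0(v)\pm\theta$.

In round $t$, activate each live edge independently with probability $a_e=\theta(1-\theta)x_t(e)$. Add to $M$ the activated edges that meet no other, and kill the vertices of all activated edges. Also kill each live vertex by an independent coin, chosen so that its total probability of death is exactly $\theta$. For a vertex of load at least $1-\xi$ the coin has probability $O(\theta^2)$. A live set $V$ survives the round with probability
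\begin{equation}\label{surv}
(1-\theta)^{|V|}\prod_e(1-a_e)^{-\max\{|e\cap V|-1,0\}}.
\end{equation}

Suppose that at time $t$ we fix a weighting $g$ of live sets of size at most 4, with total weight at most 5 and loads at most $\xi\theta^{-5}$. At times $s\ge t$ consider the sum of $g(V)(q_t/q_s)^{|V|}$ over live $V$. By \eqref{surv}, its expected change in a round is at most $\xi\theta^{-15}$. Each activation or coin affects it by at most $5\xi\theta^{-10}$, and the total variance is at most $\xi\theta^{-15}$. So w.v.h.p.\ it changes by at most $\xi^{1/3}$ in each round.

Applied to the link of $v$ at time 0, this gives the required estimate for $\ell_t(v)$. Applied to the function $h_{v,t}(v')=\sum\{x_t(e):e\ni v,v'\text{ is alive at time }t\}$ on vertices $v'\ne v$, it gives
\begin{equation}\label{hvt}
\sum\{h_{v,t}(v'):v'\text{ is alive at time }s\}\le6q_s/q_t\qquad(s\ge t).
\end{equation}
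Also, for a large constant $b$, w.v.h.p.\ no vertex lies in more than $b$ activated edges. Call a run successful if all these assertions hold.

Fix $T$ and $U$, and specify the round in which each edge of $T$ is chosen. Each vertex of $U$ survives to the end, or is killed by its coin, or lies in an activated edge meeting another one. Specify which of these happens. In a successful run we can greedily select an $\Omega(1/b)$ fraction of the vertices of the last kind, and give each of them two such edges as witnesses, with all witnesses distinct. Witnesses are not in $M$. Summed over the rounds, a coin or a pair of witnesses has probability $O(\theta\log n)$.

Call the vertices of $T$ and the survivors in $U$ \emph{tracked}, and let $s(v)$ be the time until which a tracked $v$ has to stay alive. Let $V_t$ be the set of tracked vertices with $s(v)>t$. Its survival in round $t$ is independent of the prescribed activations and coins. By \eqref{surv} it has probability at most $(1-\theta)^{|V_t|}e^{I_t}$, where
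\[
I_t=2\sum_e a_e\max\{|e\cap V_t|-1,0\}
\]
is known at the start of the round. Charge each edge in this sum to a vertex of $e\cap V_t$ with least $s(v)$. In a successful run with the specified outcome, \eqref{hvt} gives
\[
\sum_tI_t\le12\theta\sum_{v\text{ tracked}}\ \sum_{t<s(v)}q_{s(v)}/q_t\le12(5|T|+|U|).
\]
The indicator of agreement with our specification, divided by the product of the conditional probability bounds so far, is a supermartingale. Hence, up to a constant factor each, a survivor contributes $\theta$, and an edge $e$ chosen in round $t$ contributes $a_eq_t^{|e|}\le\theta q_tx(e)$. Since $\sum_t\theta q_t\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LCover}]
Take $\eps\ll p'\ll\sigma\ll p\ll\gd$. Obtain $x'$ from $x$ by subtracting $p'x(e)$ from each edge $e$ without tokens, and a further $p/n$ from each gadget edge.

Make each vertex \emph{free} independently with a probability $\varphi$, and call it \emph{reserved} otherwise. For tokens take $\varphi=1$. For ordinary and gadget vertices let $\varphi$ be the $x'$-load. For a soft vertex take $\varphi=1-\gd/2$ if it lies in a gadget edge, and $\varphi=1-\sigma/2$ if not. An ordinary vertex is then reserved with probability between $p'/3$ and $2p'$, and a gadget vertex $v$ with probability $pd_\Gamma(v)/n\pm\sigma^*$.

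Give each edge whose vertices are all free the weight $x'(e)/\prod_{v\in e}\varphi(v)$. W.v.h.p.\ the free non-soft vertices have load $1\pm\eps^*$, and the free soft vertices have load at most 1. Scale by $1-\eps^*$ and apply Lemma~\ref{LNib}. This gives an $O(x)$-spread matching and, jointly with it, an $\eps^*$-spread set of uncovered free non-soft vertices. We finish in three steps.

\emph{Tokens.} For each token, w.v.h.p.\ the edges containing it whose other vertices are reserved have $y$-weight at least $p'^5$. Let each uncovered token choose among these in proportion to $y$. By \eqref{tail}, applied to codegrees, each reserved vertex is chosen with total probability $\eps^*$. So Lemma~\ref{LTasks} gives disjoint choices. They are spread with respect to $\eps^*y/p'^5\le y$.

\emph{Ordinary vertices.} Those still uncovered form a $3p'$-spread set. W.v.h.p.\ each has $x$-weight at least $\sigma^5$ on edges whose other vertices are reserved and unused. The same argument covers them, with spread $O(p'x/\sigma^5)\le x$. Each reserved vertex is now chosen with total probability $p'^*$.

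\emph{Gadgets.} By \eqref{tail}, the uncovered vertices of a gadget agree with its reserved vertices, with $p'^*n$ exceptions. Also, each vertex of the gadget has at most $p'^*n$ edges whose soft vertex was used in the last two steps. Remove $\sigma^*n$ uncovered vertices from the larger side, so that both sides have the same number $m\sim p|\Gamma|/n$ of them.

Call an edge of $\Gamma$ between these vertices a \emph{candidate} if its soft vertex is reserved and unused. We claim that w.v.h.p., for any sets $A,B$ on opposite sides with $|A|\le|B|$ and $|A|+|B|>m$,
\begin{equation}\label{cand}
\text{at least $\gd^4m|A|$ candidates join $A$ and $B$.}
\end{equation}
If $|A|\le\gd^4m$, this holds because each vertex is in at least $\gd^3m/20$ candidates. Otherwise, each vertex has at least $0.8m$ remaining neighbors in $\Gamma'$, so $e_{\Gamma'}(A,B)\ge0.3m|A|$. By a union bound, the number of candidates is at least $\gd e_\Gamma(A,B)/3-p'^*n^2$ for all $A,B$, and (c) gives \eqref{cand}.

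By \eqref{tail}, each soft vertex is in $O(p^2n/\gd)$ candidates. So it can pick at most one of them, each with probability $q=\log^2n/(\gd^7pn)$. Within a gadget the picks are independent. By \eqref{cand} and Hall's Theorem, they contain a perfect matching except with probability $\sum_{a\ge1}(2n)^{2a+1}e^{-a\log^2n}$. These last edges are spread with respect to $(3p)^2q\le\gd/n$.
\end{proof}

\section{Additive lists}\label{Additive}

We now prove \eqref{goal} in case (II), using three lemmas that are proved in the next two sections. The first solves the problem exactly if the constraints at the cells are ignored.

\begin{lemma}\label{LFlow}
Consider a set of cells having exactly $D\ge0.99n$ members in each line. Give each of these cells in row $i$ a list of $d_i\le n$ colors. Let $W$ be a random set of the resulting triples such that $\pr(W\cap U=\emptyset)\le n^{-C_0|U|/n}$ for every $U$, where $C_0$ is a large constant. Then w.h.p.\ $W$ contains a set with $d_i$ triples in each row $i$, no two of which share a pair.
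\end{lemma}

The second colors a single line. Put $\beta=10^{-4}$.

\begin{lemma}\label{LLine}
Suppose $m$ lists each have size at least $(1-\beta)m$, where $m$ is large, and one of the following holds.

\noindent{\rm (a)} At least $m$ colors each belong to at least $m/100$ lists.

\noindent{\rm (b)} For some $\theta,\mu>0$, half the lists have size at least $(1-\theta)m$, all have size at most $\mu m/(100\theta)$, and the union of two independent random lists has expected size at least $(1+\mu)m$.

\noindent
Then there is an $O(1/m)$-spread system of distinct representatives.
\end{lemma}

The third is a version of Theorem~\ref{TKJP} that allows missing pairs and forbidden triples. For related existence results see \cite{ACM}, and for completions with spread $n^{-1+o(1)}$ see \cite{SSS,LP}.

\begin{lemma}\label{LCore}
Consider a set $X$ of cells in a subarray with at least $(1-\eps)n$ rows and columns, and a set $F$ of $(1\pm\eps)n$ colors. Suppose each line $v$ of the subarray has a set $\Lambda_v\subseteq F$ with $|\Lambda_v|=|X\cap v|\ge(1-\eps)n$. Suppose each color is in $\Lambda_v$ for equally many rows and columns, at least $(1-\eps)n$ of each. Suppose finally that each cell of $X$ lacks at most $\eps n$ colors of $F$, and each $\gc\in\Lambda_v$ is lacking from at most $\eps n$ cells of $v$. Then there is an $O(1/n)$-spread coloring of $X$ in which each line $v$ uses exactly the colors $\Lambda_v$.
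\end{lemma}

In the rest of this section, whatever is said about rows applies symmetrically to columns.

\subsection{Structure}
Take $\sqrt{\eps_0}=\gd_4\ll\gd_3\ll\gd_2\ll\gd_1$, and consider the inequality
\[
\sum\{|A_\gc|:|A_\gc|<(1-\gd_t)n\}\ge\gd_tn^2.
\]
Once true, it stays true as $t$ increases. So for some $t\le3$, neither it nor its analogue for columns changes truth value from $t$ to $t+1$. Call the rows \emph{rich} if it holds for this $t$, and \emph{poor} if not. Put $\gd=\gd_t$ and $\eps=\gd_{t+1}$, and choose
\[
\eps\ll\tau\ll\eta\ll\theta\ll\rho\ll\gd.
\]

An \emph{error} is a violation of \eqref{add}. We first make three adjustments.
\begin{itemize}
\item If the rows are poor, empty every $A_\gc$ of size less than $(1-\eps)n$.
\item Call a color \emph{dirty} if it now has more than $\sqrt\eps n^2$ errors, and empty its two sets. There are $O(\sqrt\eps n)$ dirty colors.
\item Call $\gc$ a \emph{hub} if $A_\gc$ or $B_\gc$ has size at least $(1-\tau)n$, and empty the other set, which has size $O(\sqrt\eps n)$.
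\end{itemize}
Let $F$ be the set of hubs. There are now $O(\sqrt\eps n^3)$ errors in all, and $O(\sqrt\eps n^2)$ for each color that is not dirty.

Call a pair \emph{faulty} if it has more than $\eps^{1/4}n$ errors. Call a row \emph{clean} if it has at most $\eps^{1/3}n^2$ errors and, in case the rows are poor, it lies in all but $\eps^{1/3}n$ of the nonempty $A_\gc$. All but $\eps^*n$ lines are clean. For a clean row $i$, omitting colors for which $(i,\gc)$ is faulty, put
\[
F_i=\{\gc\in F:i\in A_\gc\text{ or }B_\gc\ne\emptyset\},\qquad P_i=\{\gc\notin F:i\in A_\gc\}.
\]
A line is \emph{typical} if it is clean and $|F\sm F_v|\le\sqrt\tau n$, and \emph{exceptional} otherwise. There are $\tau^*n$ exceptional lines, and each hub is in $F_v$ for all but $\tau^*n$ typical lines. If the rows are poor, then all clean rows are typical.

Summing \eqref{add} over $j$ and $\gc$ shows that each clean row lies in $a\pm\eps^*n$ of the sets $A_\gc$, where $a=\sum|A_\gc|/n$. Hence there are $r,c$ such that, for typical $i$ and $j$,
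\begin{equation}\label{frc}
|P_i|=r\pm\tau^*n,\qquad|P_j|=c\pm\tau^*n,\qquad|F|+r+c=n\pm\tau^*n.
\end{equation}
If the rows are poor, then these $P_i$ are empty and we take $r=0$.

Call $\gc\in P_i$ \emph{wide} if $|A_\gc|\ge(1-\gd/2)n$, and \emph{narrow} otherwise. If the rows are rich, then at most $(a-\gd n+\eps^*n)/(1-\gd/2)\le a-\gd n/3$ of the $A_\gc$ are this large. So in that case
\begin{equation}\label{narrow}
\text{each clean row has at least $\gd n/4$ narrow colors.}
\end{equation}

For an exceptional row $i$, consider only its cells in typical columns. Call a triple $(ij,\gc)$ \emph{borrowed} if $\gc\in P_j$. Let $\kappa$ be the expected size of the union of the lists of two random cells, and let $\kappa'$ be the same quantity with borrowed triples deleted. An unclean row has
\begin{itemize}
\item type A (additive) if $\kappa'<n-c+\eta n$;
\item type N (nearly constant) if it is not of type A and $\kappa<n+\eta^2n$;
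\item type M (with margin) otherwise.
\end{itemize}
Rows of type N exist only if $c>0$.

For type A, take the non-dirty colors that occur unborrowed in at least $90\%$ of the cells. For type N, take the non-dirty colors that occur in at least $90\%$ of the cells. In both cases let $F_i$ consist of the hubs among them and $P_i$ of the others. For type M put $F_i=F$ and $P_i=\emptyset$. Clean exceptional rows are also assigned type A, and keep their sets.

Suppose one of $i,j$ is typical. Call $(ij,\gc)$ \emph{regular} if $\gc$ is in exactly one of $F_i\cap F_j$, $P_i$ and $P_j$. There are two exceptions: for $i$ of type N we disregard $P_j$, and for $i$ of type M every triple is regular.

We have $\kappa=\sum w+\sum w(1-w)$, with $w$ computed on the typical columns, and similarly for $\kappa'$. From this, or from \eqref{add} for clean rows, we obtain the following.
\begin{itemize}
\item A typical row has $\tau^*n^2$ irregular triples.
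\item A row of type A has $O(\eta n^2)$ irregular triples, and $|F_i|+|P_i|=n-c\pm O(\eta n)$.
\item A row of type N has $O(\eta^2n^2)$ irregular triples, and $|F_i|+|P_i|=n\pm O(\eta^2n)$.
\end{itemize}
Call a cell \emph{bad} if both its lines are exceptional or it has more than $\eta^{0.1}n$ irregular triples. Having fixed the bad cells, reset $P_i$ to $\emptyset$ in each row of type A with $|P_i|<\sqrt\eta n$. This can happen only if $r=0$.

\subsection{Labels}
Let $r'$ and $c'$ be the maxima of $|P_i|$ and $|P_j|$ over typical rows and columns. Define the set of \emph{symbols}
\[
\Sigma=F\cup\{\sR_1,\ldots,\sR_{r'}\}\cup\{\sC_1,\ldots,\sC_{c'}\}.
\]
We think of $\sR$ as a cell to be colored from its row's set $P_i$, and of $\sC$ as a cell to be colored from its column's set $P_j$.

Along with a partial coloring, we will keep at each line a multiset $\Lambda_v$ of \emph{labels}, which are symbols with the subscripts dropped. A label of row $i$ is \emph{true} if it is in $F_i$. If $i$ is typical or of type A, its other labels, except the $\sC$'s, are \emph{wild}. For type N all other labels are wild, and for type M none are. We want:

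\smallskip\noindent
(L1) $|\Lambda_v|$ is the number of uncolored cells of $v$, and each label occurs equally often in rows and in columns;

\noindent
(L2) no hub is repeated in $\Lambda_v$, and the true labels of $v$ are colors not yet used in $v$;

\noindent
(L3) the number of wild labels of $v$ is at most the number of colors of $P_v$ not yet used in $v$.

\smallskip
To arrange this, give each row a set $\Sigma_i$ of symbols. For types M and N take $\Sigma_i=\Sigma$ and $Z_i=\emptyset$. For the other rows take
\[
\Sigma_i=F_i\cup Z_i\cup\{\sC_1,\ldots,\sC_{c'}\},
\]
where $Z_i=\{\sR_1,\ldots,\sR_{|P_i|}\}$ if $i$ is typical or $P_i=\emptyset$.

It remains to define $Z_i$ for type A with $P_i\ne\emptyset$. Call a hub \emph{light} if $w(i,\gc)\le\log^{-3}n$. List the symbols $\sR_k$, then the light hubs, and then new symbols private to $i$. For an initial segment $Z$, let $\ell(Z)$ be least such that at most $n/1000$ cells of $i$ in typical columns contain more than $\ell(Z)$ colors of $Z$. As $Z$ grows, $|Z|-\ell(Z)$ increases in steps of 0 or 1. So we may choose $Z_i$ with
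\begin{equation}\label{Zi}
|Z_i|=|P_i|+\ell_i,\qquad \ell_i:=\ell(Z_i)=O(\eta n).
\end{equation}
Then $\Sigma_i$ differs from $\Sigma$ in $O(\eta n\log^3n)$ symbols.

Exclude the cells with two exceptional lines. In each row just considered, also exclude the cells with more than $\ell_i$ colors of $Z_i$, and those with fewer than $|P_i|/2$ unborrowed colors of $P_i$. At most $n/500$ cells of each line are excluded. So by \eqref{ore}, the other cells contain a set with exactly $\lceil0.99n\rceil$ cells in each line.

We give each cell $e=ij$ of this set an auxiliary list, for now treating type N exactly like type M. The list is drawn from three kinds of triples:
\begin{itemize}
\item \emph{free} triples $(e,s)$, with $s\in\Sigma_i\cap\Sigma_j$;
\item \emph{real} triples $(e,\gc)$, with $\gc\in S_e$ outside $(\Sigma_i\cap\Sigma_j)\cup P_i\cup P_j\cup Z_i\cup Z_j$;
\item \emph{fake} triples $(e,s)$, with $s\in(Z_i\sm\Sigma_j)\cup(Z_j\sm\Sigma_i)$.
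\end{itemize}
By \eqref{Zi} there are at least $n$ of these. Choose $n$, preferring free ones.

For rows of type N we also define \emph{special} lists, of size $\max\{n-|P_i|,0\}$. They consist of free triples with colors in $F_i\cap F_j$, followed by as many real triples as needed with other colors of $S_e\sm P_i$.

Call all the chosen real and fake triples \emph{extra}. A cell with both lines typical, or in a line of type M, has $\tau^*n$ extra triples. The bound is $O(\eta^2n)$ for type N. For type A it is $O(\eta n\log^3n)$, or $O(\sqrt\eta n)$ if $P_v=\emptyset$. Each non-dirty color has $\tau^*n^2$ extra triples.

Sample the real triples according to $W_1$, and the fake ones at the same rate using new randomness. Let $W$ consist of the free triples, together with those sampled extra triples that share their cell with no other. If $C_1\ge2C_0$, then $W$ satisfies the hypothesis of Lemma~\ref{LFlow}. Three applications give:
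\begin{itemize}
\item $X_0$, with $n$ triples in each row;
\item $X_1$, obtained in the same way but with the special lists and their sizes in rows of type N;
\item $X_2$, the analogue of $X_1$ for columns.
\end{itemize}

Regard these as matchings in a bipartite graph whose vertices are the row pairs and the column pairs. Its edges are the extra triples in $W$ and all free triples, the latter now allowed in every cell. At a line $v$ of type N, let free triples with colors in $F\sm F_v$ use duplicate copies of their pairs. By the Mendelsohn--Dulmage Theorem and augmentation, there is a \emph{maximum} matching $X$ covering the row pairs of $X_1$ and the column pairs of $X_2$. In particular $|X|\ge|X_0|=n^2$.

Use the real triples of $X$ as a partial coloring. Regard the cells of its fake triples as colored too; they will receive colors shortly. Let $\Lambda_v$ record the free triples of $X$ at $v$. By maximality, each hub is a label of all but $\tau^*n$ lines.

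Call the number of colored cells plus the number of labels the \emph{total} of a line. All totals are at least $n$, except possibly at lines of type N. A line with total at least $n$ has nearly all of $\Sigma$ among its labels. We make all totals equal to $n$ as follows.

(i) Give each row of type N all the symbols whose pairs $X$ leaves uncovered, taking these labels evenly from typical rows.

(ii) A special list may have caused row $i$ to use a color of $P_j$ in column $j$. For each such use, replace a $\sC$ by an $\sR$ in both $\Lambda_i$ and $\Lambda_j$ if $r>0$, and delete a $\sC$ from both if $r=0$. In the latter case column $j$ still has total at least $n$, since the pair used is not one of those covered by $X_2$.

(iii) The row totals now sum to at least $n^2$. Indeed, if $r,c>0$ the sum is $|X|$; if $r=0$ no column is short; and if $c=0$ no row is short. Bring any short rows up to $n$ by moving $\sC$'s from rows with a surplus. Do the same for columns with $\sR$'s.

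(iv) Pair the remaining units of surplus in rows with those in columns, and for each pair delete a common label. Use $\sC$ or $\sR$ if $r+c>0$. Otherwise use a common hub that has been deleted least often.

\smallskip
Now (L1) and (L2) hold, and (L3) holds at typical lines. At a row of type N, the pairs covered by $X_1$ give at least $n-|P_i|$ items, each a true label or a cell colored outside $P_i$. None of these has been removed, so (L3) holds there too.

We also have the following estimates w.v.h.p.

\smallskip\noindent
(L4) Each hub is a label of all but $\tau^*n$ lines, and each non-dirty color has been used $\tau^*n$ times. The multiset $\Lambda_v$ differs from $\Sigma$ in at most $\tau^*n$ places if $v$ is typical or of type M. The bound is $\eta^{1.8}n$ for type N, and for type A it is $\eta^{0.8}n$, or $\eta^{0.4}n$ if $P_v=\emptyset$.

\smallskip\noindent
These persist, for unfinished lines, through the next two subsections. The number of steps affecting each line is within these bounds, \eqref{tail} controls the use of colors, and arbitrary choices of labels are made evenly.

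\subsection{Repairs}
\emph{Light hubs.} Let $i$ have type A, with $P_i\neq\emptyset$. Suppose $d$ symbols of $Z_i$ are neither labels of $i$ nor used by fake triples. By \eqref{Zi}, to obtain (L3) we must remove $\ell_i-d$ wild labels without using colors of $P_i$. Assume $d<\ell_i$, and consider a set of $n\ell_i/1000$ triples, fixed in advance, that consists of $\ell_i$ triples with colors in $Z_i$ from each of $n/1000$ cells in typical columns.

Such a triple $(ij,s)$ can be used if $ij$ is uncolored, $s\in\Lambda_i$, $s$ is unused in row $i$, and one of the following applies.
\begin{itemize}
\item If $s\in\Lambda_j$, we delete $s$ from $\Lambda_i$ and $\Lambda_j$.
\item If $s\notin\Lambda_j$ and $s$ is unused in column $j$, we delete some other wild label of $i$ from both.
\item If $s$ is used in column $j$ by an extra triple in a typical row $i'$ with $s\in F_{i'}$, we uncolor $i'j$ and move the label $s$ from $\Lambda_i$ to $\Lambda_{i'}$.
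\end{itemize}
Each move preserves (L1) and (L2) and removes a wild label of $i$. Make $\ell_i-d$ moves, each using a uniformly random available triple.

We claim that w.v.h.p.\ at least half the triples are available throughout, so that these choices are $O(1/n)$-spread. Colored cells, the $d$ missing symbols and earlier moves in this row rule out $o(n\ell_i)$ triples, since the hubs are light. A hub has a sampled fake triple in row $i$ with probability $\tau^*$. A pair $(j,s)$ is in a sampled extra triple not of the third kind above with probability $\tau^*$, and is taken by an earlier such move with probability $\tau^*$. By \eqref{tail} these also rule out only $o(n\ell_i)$ triples.

\emph{Fake triples.} Give the cell of each fake triple in row $i$ a random unborrowed color of $P_i$ that is unused in both its lines. There are at least $\sqrt\eta n/4$ choices. The set of cells with sampled fake triples is $O(\eta\log^4n)$-spread, so this step is $(1/n)$-spread. Now (L3) holds everywhere.

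\emph{Bad cells.} Color the uncolored bad cells $ij$ one at a time, each with a random color $\gc\in S_{ij}$, deleting a common label of $i$ and $j$. We disallow:
\begin{itemize}
\item colors used in either line, and hubs outside $\Lambda_i\cap\Lambda_j$;
\item the colors of $P_v$, for $v\in\{i,j\}$ with $|P_v|\le n/10$;
\item the colors of $P_i\cap P_j$, if $i$ and $j$ have no common wild label.
\end{itemize}
In the last situation (L4) gives $|P_i|+|P_j|\le(1+o(1))n$. So at least $n/4$ colors are always allowed. If $\gc$ is a hub, delete the label $\gc$. Otherwise delete a common label that is wild for each $v\in\{i,j\}$ with $\gc\in P_v$; by (L4) there is one. This preserves (L1)--(L3) and is $(4/n)$-spread.

\subsection{Unclean lines}
We finish these one at a time. The uncolored cells of an unclean row $i$ lie in typical columns and are not bad. In a cell $ij$ we allow only colors unused in both lines, and allow a hub only if it is a true label of both. For type N we allow only colors of $F_i\cup P_i$. Let $c_i$ be the number of $\sC$'s in $\Lambda_i$. We must use at most $c_i$ borrowed triples.

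For types M and N, the bound $\kappa'\ge n-c+\eta n$ and \eqref{frc} give at least $\eta n^2/5$ allowed triples that are unborrowed and whose colors are not hubs. For these types, begin by choosing $\eta^2n/100$ such triples by the random greedy procedure.

For all types, next set aside a uniformly random set $Q$ of $\min\{c_i,\lfloor n/2\rfloor\}$ uncolored cells. We apply Lemma~\ref{LLine} twice.

\emph{First application.} Take the $m\ge n/3$ uncolored cells outside $Q$. Their lists consist of their allowed unborrowed colors (for type A, only those in $F_i\cup P_i$), together with $c_i-|Q|$ dummy colors common to all. Since the cells are not bad, every list has size at least $m-O(\eta^{0.1}n)$.
\begin{itemize}
\item For type A, the true labels, the unused colors of $P_i$ and the dummies number at least $m$, by (L3). By (L4) each is w.v.h.p.\ in most of the lists. So (a) holds.
\item For types M and N, w.v.h.p.\ half the lists have size at least $m-O(\eta^{1.8}n)$, and the expected union of two lists has size at least $m+\eta n/2$. So (b) holds.
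\end{itemize}

\emph{Second application.} This is needed only if $c>0$. Take $Q$ together with the cells that received dummies. Their number $m$ is at most $c_i$, and $Q$ makes up at least about half of them. The lists are the allowed colors (for type A, only the borrowed ones), and again have size at least $m-O(\eta^{0.1}n)$.
\begin{itemize}
\item For type N, (L3) gives (a).
\item For type M, all lists have size at least $m-\tau^*n$. The bound on $\kappa$ is w.v.h.p.\ inherited by $Q$, giving expected union at least $m+\eta^2n/10$. So (b) holds.
\item For type A, \eqref{narrow} for columns gives expected union at least $m+\gd^2n/100$. So (b) holds.
\end{itemize}
These choices are $O(1/n)$-spread. (When $m$ is small, the cells of the second application are exactly those of $Q$, which is $O(m/n)$-spread.)

It remains to distribute $\Lambda_i$ among the newly colored cells, deleting each label from the corresponding column. A cell colored by a hub takes that hub, and a borrowed triple takes $\sC$. If $i$ has type A and $P_i=\emptyset$, then all true labels have been used and any labels left are $\sC$'s. In all other cases at least $\eta^2n/100$ cells and labels are left. By (L4), each is incompatible with only $\tau^*n$ of the others, so Hall's Theorem matches them. Thus (L1)--(L3) are preserved.

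\subsection{Clean lines}
If $r=c=0$, then all clean lines are typical and all their labels are true. Lemma~\ref{LCore}, with parameter $\eta^*$, completes the coloring. So assume $r+c>0$.

Replace each wild hub label of a clean row by $\sR$, and make the same replacement in a typical column, choosing these columns evenly. Then shrink each $P_i$ to a uniformly random set of its unused colors, as many as there are $\sR$'s in $\Lambda_i$. This is possible by (L3), and discards $\eta^*n$ colors. Let $p_v$ be the number of narrow colors left in $P_v$. It is at least $\gd n/5$ on a rich side and zero on a poor one.

For a hub $\gc$, let $A'_\gc$ and $B'_\gc$ be the rows and columns having $\gc$ as a label. For a color $\gc$ that is wide for rows, let $A'_\gc=\{i\text{ clean}:\gc\in P_i\}$. Let $B'_\gc$ be a uniformly random set of $|A'_\gc|$ clean columns in which $\gc$ is unused and not faulty.

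There are enough such columns. Only $\eps^*n$ columns are unclean or faulty for $\gc$. Only $\eps^*n^2$ triples of color $\gc$ lie outside the rows of $A_\gc$, so w.v.h.p.\ $\eps^*n$ of them have been used. Every other use of $\gc$ has removed a row of $A_\gc$ from consideration. Finally $|A_\gc|\le(1-\tau)n$ and $\eps\ll\tau$.

For each of these colors, give weight $1/|A'_\gc|$ to its triples in uncolored cells of $A'_\gc\times B'_\gc$. W.v.h.p.\ the pairs involved have load $1\pm\eta^*$, and an uncolored cell $ij$ has load
\[
z_{ij}=1-(p_i+p_j)/n\pm\eta^*.
\]
Independently make each uncolored cell \emph{ordinary} with probability $\max\{z-\theta,0\}$ and \emph{soft} with probability $2\theta$. Multiply the weights by $1/z$ in ordinary cells, by $\min\{1,\theta/z\}/(2\theta)$ in soft cells, and by 0 elsewhere. This preserves expected weights, and gives load 1 to ordinary cells and load at most $1/2$ to soft ones.

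Each color gives a gadget on its pairs, with $\Gamma$ given by the soft cells and $\Gamma'$ complete. Lemma~\ref{LCover}, with $x=y$ and with $\theta$ in place of $\gd$, gives a perfect matching of $A'_\gc$ with $B'_\gc$ for each $\gc$, and these matchings are disjoint and cover all ordinary cells. After averaging over the kinds of the cells, they are $O(1/n)$-spread.

By (L1), exactly $\sum_ip_i+\sum_jp_j$ cells remain. We assign each of them to one of its lines, so that each line $v$ receives $p_v$ cells. If only the rows are rich, (L1) says we can simply assign each cell to its row.

If both sides are rich, extend the random classification above with three more kinds. A cell is \emph{gray} with probability $\rho$, a \emph{row cell} with probability $p_i/n-\rho/2$, and a \emph{column cell} with the remaining probability, $p_j/n-\rho/2\pm O(\theta)$. Assign row cells to their rows, and column cells and leftover soft cells to their columns. Each line then needs half of its gray cells, to within $O(\theta n)$. W.v.h.p.\ the gray cells form a $(\rho n/3)$-expander, so Lemma~\ref{LDeg} completes the assignment.

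In both cases, a cell can be assigned to $v$ only if its kind lies in a set of probability at most $p_v/n+\rho$. For a cell $ij$ assigned to $i$, give weight $1/p_i$ to each triple whose color is narrow in $P_i$, unused in column $j$, and not in $P_j$.

W.v.h.p.\ the cells, and the pairs $(v,\gc)$ with $\gc\in P_v$ narrow, have load $1\pm\eta^*$. By narrowness, all other pairs have load at most $(1-\gd/2)(1+O(\rho/\gd))\le1-\gd/3$. The cells assigned to $v$ and its narrow pairs form a nearly complete gadget with equal sides. A last application of Lemma~\ref{LCover} colors all remaining cells, with spread $O((p_v/n+\rho)/p_v)=O(1/n)$.

This proves \eqref{goal} and, given Lemmas~\ref{LFlow}--\ref{LCore}, Theorem~\ref{TMain}. Only $\tau^*n^2$ triples were taken from $W_1$, so the spread bound also gives the count $(cn)^{n^2}$ stated in Section~\ref{Intro}.

\section{Matchings}\label{Matchings}

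The first proof counts small cuts, in the spirit of \cite{Kar,GKK}. The second uses a random $K$-out graph, as in \cite{PSSS}.

\begin{proof}[Proof of Lemma~\ref{LFlow}]
Suppose the conclusion fails. By the max-flow min-cut theorem there are a set $I$ of rows and a set $K$ of pairs, with $|K|<\sum_{i\in I}d_i$, such that $K$ meets every triple of $W$ in the rows of $I$. Choose $I$ minimal, and from now on consider only triples and row pairs in these rows.

Let $K_\gc$ be the set of pairs of $K$ with color $\gc$. We may assume $K$ is \emph{normalized}: if $|K_\gc|\ge|I|$, then $K_\gc$ consists of all $|I|$ row pairs of that color. By minimality, each row $i\in I$ has fewer than $d_i$ pairs in $K$.

Let $U$ be the set of triples that $K$ misses, and write $|U|=tD$. Let $c_\gc\ge0$ be $D|K_\gc|$ minus the number of triples met by $K_\gc$. Counting triples gives
\[
|U|\ge D+\sum c_\gc.
\]
So $t\ge1$, and the numbers $b_\gc=c_\gc+|U_\gc|$ sum to at most $2tD$. Since $\pr(W\cap U=\emptyset)\le n^{-C_0t/2}$, it suffices to show that there are only $n^{O(t)}$ possibilities for $(I,K)$ with $|U|\le tD$.

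Let $J$ be the set of columns with a pair in $K$. Each of our cells in $I\times\overline J$ contains a triple of $U$, and each in $\overline I\times J$ contributes at least 1 to $\sum c_\gc$. The cells form an $(n/3)$-expander, so $I\cup J$ or its complement has size at most $6t$. Thus there are $n^{O(t)}$ possibilities for $I$. Fix one.

Call a pair \emph{odd} if it is in $K$ and is the only member of $K$ in fewer than $0.9D$ triples, or if it is outside $K$ and is in more than $0.1D$ triples of $U$. There are at most $20b_\gc/D$ odd pairs of color $\gc$.

If $K_\gc$ contains a row pair that is not odd, then it has at most $0.11n$ column pairs. In that case, apart from odd pairs, its row pairs are exactly those lying in at least $D/2$ triples. Otherwise all its row pairs are odd. The same holds for columns. So $K_\gc$ is determined by two bits and its odd pairs. It follows that the colors with $b_\gc\ge D/20$, and their sets $K_\gc$, can be specified in $n^{O(t)}$ ways.

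It remains to show that each color has at most one normalized $K_\gc$ with $b_\gc<D/20$. Such a set gives no odd pairs. Suppose $K_\gc$ and $K'_\gc$ are two of them, and take $a\in K_\gc\sm K'_\gc$. On the side opposite to $a$, $K_\gc$ has at most $0.11n$ pairs and $K'_\gc$ has at least $0.85D$. The lines of the latter pairs contain a triple of color $\gc$ in all but $D/20$ of their cells, in total.

So every line on the side of $a$ has more than $n/2$ triples of color $\gc$ whose opposite pair is not in $K_\gc$. Hence $K_\gc$ contains all $n$ pairs on the side of $a$. Since $c_\gc<D/20$, the color has more than $nD-D/20$ triples, which forces $|K'_\gc|\ge n$ as well. By normalization $K_\gc=K'_\gc$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LLine}]
Call a color \emph{heavy} if it is in at least $m/100$ lists. If there are fewer than $m$ heavy colors, let their number be $m-k$; otherwise put $k=0$.

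Suppose first that $0<k\le10\beta m$, so (b) holds. We begin by matching $k$ lists to non-heavy colors by the random greedy procedure.
\begin{itemize}
\item If $k\ge2\theta m$, then half the lists have at least $k/2$ such colors. Keep $\lceil k/2\rceil$ from each. This gives at least $km/4$ incidences, and each step destroys at most $k+m/100$.
\item If $k<2\theta m$, then the hypothesis on unions gives at least $\mu m^2/2$ non-heavy incidences, and each step destroys at most $3\mu m/(100\theta)$.
\end{itemize}
In both cases more than half the incidences remain throughout, so these choices are $O(1/m)$-spread. Removing them, we may assume that all lists have size at least $(1-2\beta)m$ and that $m$ colors are each in at least $m/200$ lists. The only other possibility is $k>10\beta m$.

Let $K$ be a large constant. Each list picks $K$ of its colors at random and, in the first case, each of the $m$ distinguished colors picks $K$ of its lists. It suffices to show that the picks satisfy Hall's condition with probability at least $1/2$.

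Consider a set of $x$ lists. Suppose that any set of fewer than $x$ colors makes up, on average, at most a fraction $\varphi$ of these lists. By the AM--GM inequality, their picks include fewer than $x$ colors with probability at most
\[
\binom{Kx}{x}\left(\frac{K\varphi}{K-1}\right)^{(K-1)x}.
\]
We may take $\varphi=\min\{2x/m,1-\beta\}$ if $x\le(1-4\beta)m$. If $k>10\beta m$ we may do so for all $x$, since for $x\ge m/2$ the average list contains at most $m-k+k/50$ of any $m$ colors. For these $x$, multiplying by $\binom mx$ and summing gives less than $1/4$.

In the remaining case $q=m-x\le4\beta m$, and a violation requires $q+1$ distinguished colors to make all their picks among $q$ lists. The probability of this is at most
\[
\sum_{q\le4\beta m}\binom mq\binom m{q+1}(200q/m)^{K(q+1)}<1/4.\qedhere
\]
\end{proof}

\section{Halving}\label{Halving}

It remains to prove Lemma~\ref{LCore}. We follow Jain and Pham \cite{JP} in splitting graphs recursively under the Local Lemma distribution, correcting degrees on a small random set of edges (compare \cite{KKKMO}). The use of connected sets to preserve expansion is as in \cite{BL}. The additional issue here is that K\"onig's Theorem, which ends the recursion, tolerates neither missing pairs nor forbidden triples.

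\begin{lemma}\label{LHalf}
Let $d$ be large and $d^{-1/10}\le\lambda\le1/100$. Let $G$ be a bipartite $a$-expander with maximum degree at most $d$, where $a\ge d/10$. Let $t_v=d_G(v)/2\pm\lambda^2d$ be integers with equal sums on the two sides. Then there is a random partition of $G$ into two $((1-2\lambda)a/2)$-expanders, the first with degrees $t_v$, in which any $k$ edges go to specified parts with probability at most $((1+2\lambda)/2)^k$.
\end{lemma}

\begin{proof}
Independently make each edge gray with probability $\lambda$, and otherwise red or blue with equal probabilities. For each connected set $S$ of at most half the vertices, consider the bad event that, for some color, the number of edges leaving $S$ differs from its mean by more than $\lambda^2d|S|$. This has probability at most $e^{-\sqrt d|S|}$.

A vertex lies in at most $(ed)^s$ connected sets of size $s$. So with $z_S=d^{-3|S|}$, the events involving a given edge have total weight at most $2/d$. Thus \eqref{LLL} applies, and conditioning on no bad event costs a factor $1+O(1/d)$ per specified edge.

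The bounds extend to disconnected sets by summing over components. So the red and blue graphs have the required expansion, and the gray graph is a $6\lambda^2d$-expander. The number of gray edges that must be added to the red ones at $v$ is within $3\lambda^2d$ of half its gray degree. Lemma~\ref{LDeg} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LCore}]
Choose constants $b,q,Q$, each large in terms of the previous one, with $b$ large in terms of the exponent of $\eps$, and with $q$ and $Q$ powers of 2. Let $t$ be a power of 2 with $\eps^{-1/4}\le n/t<2\eps^{-1/4}$, and put $K=\lfloor|F|/t\rfloor$. Form $t$ \emph{groups} of $K$ colors at random, numbered from 0, leaving fewer than $t$ colors over.

Call a line $v$ \emph{defective} for a group if $\Lambda_v$ lacks one of its colors. Call a cell \emph{barred} from the group if its list lacks one. For a line, or a cell of $X$, this has probability $O(\eps^{3/4})$. So we may fix the groups so that, among any $\eps^{-1/4}$ consecutive groups, it happens fewer than $b$ times for each line and each cell of $X$. Each group has $O(\eps^{3/4}n)$ defective lines.

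\emph{Holes.} Number the rows, and the columns, consecutively. The \emph{hole} of group $g$ consists of its defective lines, the rows $i\equiv g$, and the columns $j\equiv g+\lfloor g/Q\rfloor$, modulo $Q$. Add $O(\eps^{3/4}n)$ further lines so that equally many rows and columns lie outside the hole, adding no line twice among $\eps^{-1/4}$ consecutive groups. The lines outside the hole form the \emph{support} of the group.

For each color $\gc$ in turn, consider the lines $v$ of its hole with $\gc\in\Lambda_v$. (For a leftover color take all lines with $\gc\in\Lambda_v$.) There are equally many rows and columns among them, at least $(1-o(1))n/Q$ of each. Match them using unused cells of $X$ that contain $\gc$, by Lemma~\ref{LLine}(a).

To see that the lemma applies, note that each combination of a row residue and a column residue occurs for $(1+o(1))n/Q^2$ colors. By \eqref{tail}, w.v.h.p.\ each line has only $o(n)$ cells used in other ways. So each line always has at most $2n/Q^2$ unavailable cells in the current hole. These matchings are $O(1/n)$-spread.

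The remaining cells form a graph $G$ in which the degree of each line is $K$ times the number of supports containing it. This is at least $(1-2/Q)n$, so $G$ is a $0.45Kt$-expander.

\emph{From $G$ to blocks.} Repeatedly bisect the interval of groups, splitting the graph by Lemma~\ref{LHalf} so that the same description of the degrees holds in each part. Stop at \emph{blocks} of $q$ groups.

For an interval of $t'$ groups take $d=Kt'$. The required degrees are within $O(bK(1+\eps^{1/4}t'))$ of half the current ones. So we may take $\lambda=O(\sqrt{b/t'})+\eps^*$, and these values have a small sum. Each block therefore receives a $0.4qK$-expander, and the assignment of cells to blocks is $(2q/t)$-spread.

\emph{From blocks to groups.} Fix a block. Call a line \emph{abnormal} if it lies in one of the block's holes, and \emph{normal} otherwise. There are $O(qn/Q)$ abnormal lines. Let $\alpha$ be a suitable multiple of $q^2/Q$. By \eqref{tail}, w.v.h.p.\ each line has at most $\alpha K$ abnormal neighbors in the block's graph, and at most $\alpha K$ edges that are barred from a group whose support contains it.

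First take each edge that joins two abnormal lines, or is barred from a group whose support contains both its ends. Assign it to any group from which it is not barred and whose support contains its ends; there is one, since $q>3b+4$. Next let each abnormal line distribute its other edges so that it has exactly $K$ in each group whose support contains it.

What is left is a $0.39qK$-expander on the normal lines, each of which still needs $K-O(\alpha K)$ edges in each group. Supply these by $\log_2q$ further rounds of Lemma~\ref{LHalf}, with $\lambda=O(\sqrt\alpha)$.

Each group now has a $K$-regular graph on its support, with no barred edges, which contains a $0.3K$-expander on the normal lines. Consider a set with $s_1$ normal and $s_2$ abnormal lines. After complementing if necessary, it contains at most half the normal lines. It is then left by at least $0.3Ks_1+(1-\alpha)Ks_2-\alpha Ks_1$ edges. So the graph is a $(K/4)$-expander.

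\emph{From groups to colors.} Repeatedly bisect the colors of each group as evenly as possible, and split its graph into regular parts of the corresponding degrees, using Lemma~\ref{LHalf} with $\lambda=d^{-1/10}$. Stop when the degree falls below a suitable constant, and color by K\"onig's Theorem. The values of $\lambda$ again have a small sum, so this stage is $O(1/K)$-spread. The total spread is $O(q/(tK))=O(1/n)$.
\end{proof}

\section{Discussion}\label{Disc}

Theorem~\ref{TMain} does not extend to all $d$-regular bipartite graphs with lists of size $d$, even when the lists are equal. Delete an edge from each of many copies of $K_{d,d}$, and join the copies in a ring by new edges that restore regularity. In any $d$-edge-coloring the new edges all have the same color. So for a long ring, even random sublists of size $d/2$ fail. One extra color removes this obstruction, and it would be interesting to know whether arbitrary lists of size $d+1$ can always be sparsified on bipartite graphs.

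We have not tried to optimize $C$. For equal lists, each of the $2n^2$ pairs must survive, which requires $C\ge2$. The analogue of the theorem of \cite{KK1} would say that any $C>2$ suffices for every choice of lists. Our use of Theorem~\ref{TFKNP} loses too much to decide this.

\begin{thebibliography}{99}

\bibitem{AA} N. Alon and S. Assadi, Palette sparsification beyond $(\Delta+1)$ vertex coloring, APPROX/RANDOM 2020.

\bibitem{ACM} L. J. Andr\'en, C. J. Casselgren and K. Markstr\"om, Restricted completion of sparse partial Latin squares, arXiv:1608.07383.

\bibitem{AK} V. Ashvinkumar and C. Kenney, Palette sparsification via FKNP, arXiv:2408.12835.

\bibitem{ACK} S. Assadi, Y. Chen and S. Khanna, Sublinear algorithms for $(\Delta+1)$ vertex coloring, SODA 2019.

\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, \emph{Combinatorica} 26 (2006), 495--519.

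\bibitem{DKP} M. Delcourt, T. Kelly and L. Postle, Thresholds for $(n,q,2)$-Steiner systems via refined absorption, arXiv:2402.17858.

\bibitem{ERT} P. Erd\H{o}s, A. L. Rubin and H. Taylor, Choosability in graphs, \emph{Congr. Numer.} 26 (1979), 125--157.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{Gal} F. Galvin, The list chromatic index of a bipartite multigraph, \emph{J. Combin. Theory Ser. B} 63 (1995), 153--158.

\bibitem{GKK} A. Goel, M. Kapralov and S. Khanna, Perfect matchings via uniform sampling in regular bipartite graphs, \emph{ACM Trans. Algorithms} 6 (2010).

\bibitem{HSS} B. Haeupler, B. Saha and A. Srinivasan, New constructive aspects of the Lov\'asz Local Lemma, \emph{J. ACM} 58 (2011).

\bibitem{JP} V. Jain and H. T. Pham, Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings, arXiv:2212.06109.

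\bibitem{Jan} J. C. M. Janssen, The Dinitz problem solved for rectangles, \emph{Bull. Amer. Math. Soc.} 29 (1993), 243--249.

\bibitem{KK1} J. Kahn and C. Kenney, Asymptotics for palette sparsification, arXiv:2306.00171.

\bibitem{KK2} J. Kahn and C. Kenney, Asymptotics for palette sparsification from variable lists, arXiv:2407.07928.

\bibitem{KKKMO} D. Y. Kang, T. Kelly, D. K\"uhn, A. Methuku and D. Osthus, Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor, arXiv:2206.14472.

\bibitem{Kar} D. R. Karger, Random sampling in cut, flow, and network design problems, \emph{Math. Oper. Res.} 24 (1999), 383--413.

\bibitem{Kee} P. Keevash, The optimal edge-colouring threshold, arXiv:2212.04397.

\bibitem{LP} T. Lesgourgues and L. Postle, A combinatorial proof of Hilton's conjecture and beyond, arXiv:2609.28966.

\bibitem{LoP} L. Lov\'asz and M. D. Plummer, \emph{Matching Theory}, North-Holland, 1986.

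\bibitem{PSSS} H. T. Pham, A. Sah, M. Sawhney and M. Simkin, A toolkit for robust thresholds, arXiv:2210.03064.

\bibitem{SSS} A. Sah, M. Sawhney and M. Simkin, Threshold for Steiner triple systems, arXiv:2204.03964.

\bibitem{Sri} A. Srinivasan, Distributions on level-sets with applications to approximation algorithms, FOCS 2001.

\end{thebibliography}

\end{document}
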